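\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts,enumerate,mathtools}
\usepackage[a4paper,margin=3truecm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{\bf Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rnd}{(\R^d)^N}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\LL}{\mathrm{LL}}
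\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\re}{Re}

\title[From single electron densities to potentials]{From single electron densities to potentials: differentiability of the universal functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lieb's universal density functional on $\R^d$, as a function of $\sqrt\rho$, is Fr\'echet differentiable at every connected density of finite kinetic energy, and in particular at the ground state densities of all atoms and molecules. The norm is a weighted Sobolev norm in general, and the plain $H^1$ norm if, for instance, $\sqrt\rho$ is strictly positive and belongs to $H^2$. Hence the exchange-correlation potential exists as a functional derivative. We show that it is a function and that it depends continuously on the density.
\end{abstract}

\maketitle

\section{Introduction}

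A system of $N$ fermions in $\R^d$, each with $q$ spin states, is described by a wave-function $\psi \in H^1(\rnd;(\C^q)^{\otimes N})$ which is antisymmetric under joint permutations of positions and spins. Electrons correspond to $d=3$, $q=2$. We write $X = (x_1,\dotsc,x_N) = (x_1,Y)$ for the positions.

A mixed state will be represented by a sequence $\Psi = (\psi_k)_{k\geq1}$ of wave-functions with $\sum_k \norm{\psi_k}_{H^1}^2 < \infty$, that is, by an $H^1$ function with values in the Hilbert space $\ell^2\otimes(\C^q)^{\otimes N}$. The space of these sequences is called $\cW$, and no normalization is imposed. The single particle density and the internal energy of $\Psi$ are
\[
 \rho[\Psi](x) = N\int |\Psi(x,Y)|^2\,dY, \qquad
 \cE(\Psi) = \int \big(|\nabla\Psi|^2 + W|\Psi|^2\big)\,dX,
\]
where $W(X) = \sum_{i<j} w(x_i-x_j)$. Throughout the paper $w$ is measurable and even, and
\begin{equation}\label{hyp-w}
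 w \geq 0, \qquad \int w h^2 \leq C\norm{h}_{H^1}^2 \quad\text{for all } h\in H^1(\R^d).
\end{equation}
This covers the Coulomb repulsion in $\R^3$, as well as $w=0$.

Density functional theory \cite{HK,KS} rests on the universal functionals of Lieb \cite{Lieb} and of Levy and Lieb \cite{Levy,Lieb},
\[
 F[\rho] = \inf\{\cE(\Psi) : \Psi\in\cW,\ \rho[\Psi]=\rho\}, \qquad
 F_\LL[\rho] = \inf\{\cE(\psi) : \rho[\psi]=\rho\},
\]
the second infimum running over single wave-functions. From \cite{Lieb} (see also \cite{LLS}) we know that
\begin{itemize}
 \item $F[\rho]$ and $F_\LL[\rho]$ are finite exactly when $\sqrt\rho\in H^1(\R^d)$;
 \item $F$ is convex; with our conventions it is also $1$-homogeneous, hence subadditive;
 \item the ground state energy in an external potential $v$ is the infimum of $F[\rho]+\int v\rho$ under the constraint $\int\rho=N$.
\end{itemize}
Let $T$ be the functional $F$ for $w=0$. The exchange-correlation energy is
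\[
 E_\xc[\rho] = F[\rho]-T[\rho]-\frac12\iint w(x-y)\rho(x)\rho(y)\,dx\,dy.
\]

The theory is used by differentiating these functionals. Its Euler equation reads $\delta F/\delta\rho + v = \text{const}$, and the Kohn--Sham equations contain the potential $v_\xc = \delta E_\xc/\delta\rho$. Do these derivatives exist? In the space $L^1\cap L^3$ used in \cite{Lieb} they do not. A positive answer was claimed in \cite{EE}, but Lammert \cite{Lam} showed that $F$ is neither continuous nor G\^ateaux differentiable there. He did obtain directional derivatives at ground state densities, under positivity and second order regularity assumptions. Differentiability has been recovered by regularizing the functional \cite{KETH}, and on one-dimensional bounded domains \cite{Sutter,Corso,CL}. Recently Su and Liu \cite{SL} proved that on a closed manifold the non-interacting functional is analytic, in spaces such as $W^{2,p}$, near the densities of potentials with a positive Fermi gap. To our knowledge the question has remained open for interacting electrons in $\R^3$, and for $E_\xc$ in any dimension $d\geq2$; see the discussion in \cite{Corso}.

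The natural variable is $f=\sqrt\rho\in H^1$. Lieb asked in \cite[Question 2]{Lieb} whether a small perturbation of $f$ in $H^1$ can be followed by a small perturbation of the wave-function, and Bindini and De Pascale \cite{BDP} showed that it can for real symmetric wave-functions. That question concerns the continuity of the constrained search. Here we determine its first order behaviour. From now on $H^1$ stands for $H^1(\R^d;\R)$, and
\[
 \cF(g) = F[g^2], \qquad g\in H^1 .
\]
We fix $f\in H^1$ with $f\geq0$ and $f\neq0$, and we write $\rho=f^2$.

\begin{defi}
 A measurable set $A\subseteq\R^d$ \emph{splits} $f$ if $f\one_A\in H^1$. We say that $f$, or $\rho$, is \emph{connected} if $f\one_A=0$ or $f\one_A=f$ for every such $A$. Moreover, $X_f$ is the Hilbert space of all $h\in H^1$ which vanish a.e.\ on $\{f=0\}$ and satisfy
 \[
  \norm{h}_f^2 := \norm{h}_{H^1}^2+\int_{\{f>0\}} h^2\,\frac{|\nabla f|^2}{f^2} < \infty .
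 \]
\end{defi}

The space $X_f$ contains $f$ and every $h\in H^1$ with $|h|\leq Cf$. It is the whole of $H^1$ if $\log\rho$ is Lipschitz. Our main results are the following.

\begin{thm}\label{main-1}
 If $f$ is connected, then $\cF$ is Fr\'echet differentiable at $f$ in $X_f$. More precisely, there is a unique $V=V[\rho]\in L^1(\rho\,dx)$ such that $h\mapsto\int Vfh$ is a bounded functional on $X_f$ and
 \begin{equation}\label{expansion}
  \cF(f+h) = \cF(f)+2\int\nabla f\cdot\nabla h+2\int Vfh+o(\norm{h}_f).
 \end{equation}
 The function $V$ is bounded from below.
\end{thm}

\begin{thm}\label{main-2}
 Let $f$ be connected and a.e.\ positive, and assume that $|\nabla f|^2/f\in H^{-1}$. Then $\cF$ is Fr\'echet differentiable at $f$ in $H^1$: formula \eqref{expansion} holds for all $h\in H^1$, with remainder $o(\norm{h}_{H^1})$. The assumptions are satisfied by every $f\in H^2(\R^d)$ which is locally bounded away from zero.
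\end{thm}

\begin{thm}\label{main-3}
 Let $\rho_n,\rho$ be connected and $\sqrt{\rho_n}\to\sqrt\rho$ in $H^1$. Then $\rho_nV[\rho_n]\to\rho V[\rho]$ in $L^1(\R^d)$.
\end{thm}

Writing $V_0[\rho]$ for the function $V[\rho]$ when $w=0$, we obtain the exchange-correlation potential.

\begin{coro}\label{coro-xc}
 Let $\rho=f^2$ be connected and $v_\xc[\rho]=V[\rho]-V_0[\rho]-w*\rho\in L^1(\rho\,dx)$. Then, for $\rho'=(f+h)^2$ with $h\in X_f$,
 \[
  E_\xc[\rho'] = E_\xc[\rho]+\int v_\xc[\rho]\,(\rho'-\rho)+o(\norm{h}_f).
 \]
 On connected densities, the map $\sqrt\rho\mapsto\rho\,v_\xc[\rho]$ is continuous from $H^1$ to $L^1$.
\end{coro}

Connectedness cannot be dropped (Remark \ref{example}), but it holds for Coulomb systems.

\begin{thm}\label{main-4}
 Let $d=3$, $w=|x|^{-1}$ and $v=-\sum_{m=1}^M Z_m|x-R_m|^{-1}$. Let $\rho=f^2$ be the density of a normalized ground state, pure or mixed, with energy $E$. Then $\rho$ is connected and
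 \begin{align}
  F[(f+h)^2] &= F[\rho]-2\int\Big(v-\frac EN\Big)fh+o(\norm{h}_f), \label{euler}\\
  T[(f+h)^2] &= T[\rho]-2\int\Big(v+w*\rho+v_\xc[\rho]-\frac EN\Big)fh+o(\norm{h}_f). \label{euler-KS}
 \end{align}
 If $E$ is a simple isolated eigenvalue, then \eqref{euler} also holds with $F_\LL$ in place of $F$.
\end{thm}

Notice that no spectral gap and no non-degeneracy are required for $F$, $T$ or $E_\xc$. Formula \eqref{euler-KS} should be compared with the molecule constructed in \cite{OAI}, whose density has no Kohn--Sham potential in $L^{3/2}+L^\infty$: by our theorem $T$ is still differentiable at that density, with a potential in $L^1(\rho\,dx)$.

Let us also say what is not proved. We do not know whether every molecular density satisfies the assumption of Theorem \ref{main-2}, which is why Theorem \ref{main-4} is stated in $X_f$. We do not treat the kinetic functional restricted to Slater determinants. Finally, the densities with $\int\rho\neq N$ are only a device which fixes the additive constant in $V$; the number of particles is always $N$.

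\subsection*{Outline of the paper}

We subtract the von Weizs\"acker energy from $\cF$ and study the remainder. Two ideas come from \cite{BDP}: the use of weighted Sobolev spaces, and the scheme in which a state is first damped and the missing density is then supplied separately. Section \ref{sec-weighted} sets up the weighted calculus. Section \ref{sec-trial} contains the key construction: a density can be added at the price of its von Weizs\"acker energy, with constant exactly one, plus a multiple of its mass. In Section \ref{sec-bounded} we treat bounded relative perturbations. There $V$ is obtained as a subgradient, as the potential is in \cite{Lieb,Sutter}, and its uniqueness is proved without unique continuation. In Section \ref{sec-sobolev} we remove the boundedness and prove Theorems \ref{main-1} and \ref{main-2}. Sections \ref{sec-continuity} and \ref{sec-ground} are devoted to Theorems \ref{main-3} and \ref{main-4}.

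\section{Weighted gradients and the excess energy}\label{sec-weighted}

All constants may depend on $d$, $N$ and $w$. We use freely that the gradient of a Sobolev function vanishes a.e.\ on its zero set. Quotients by $f$ are set to $0$ on $\{f=0\}$.

We recall the inequality of M. and T. Hoffmann-Ostenhof \cite{HO}, which requires no symmetry. If $\Phi,\nabla_1\Phi\in L^2(\rnd)$ and $g(x)=\norm{\Phi(x,\cdot)}_2$, then
\begin{equation}\label{HO}
 g\in H^1,\qquad g\nabla g=\re\int\langle\Phi,\nabla_1\Phi\rangle\,dY,\qquad \norm{\nabla g}_2\leq\norm{\nabla_1\Phi}_2 .
\end{equation}

Let $\Psi\in\cW$ have density $f^2$. We put $\bb=\nabla f/f$ and
\begin{align*}
 D_i\Psi&=\nabla_i\Psi-\bb(x_i)\Psi, & J_i&=\re\langle\Psi,D_i\Psi\rangle,\\
 e&=\sum_{i=1}^N|D_i\Psi|^2+W|\Psi|^2, & \mu(x)&=N\int e(x,Y)\,dY .
\end{align*}
By \eqref{HO} we have $\int J_1\,dY=0$, and therefore $\cE(\Psi)=\norm{\nabla f}_2^2+\int e$. The function $\mu$ is integrable and vanishes a.e.\ on $\{f=0\}$. The \emph{excess energy}
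\[
 \cG(g)=\cF(g)-\norm{\nabla g}_2^2,\qquad g\in H^1,
\]
is thus non-negative, and it only depends on $|g|$. This splitting of the energy is the one of \cite{LPS}.

\begin{defi}
 If $h\in H^1$ vanishes a.e.\ on $\{f=0\}$ and $\eta=h/f$, the weighted gradient of $\eta$ is $D\eta=(\nabla h-\eta\nabla f)/f$. We denote by $\cB$ the space of bounded functions $\eta$ on $\{f>0\}$ such that $f\eta\in H^1$.
\end{defi}

For $\eta\in\cB$ we have $\int\rho|D\eta|^2<\infty$. Bounded Lipschitz functions belong to $\cB$.

\begin{lemma}\label{calculus}
 \begin{enumerate}[(i)]
  \item Let $h,\eta$ be as above. Let $\phi\colon\R\to\R$ be Lipschitz and piecewise $C^1$, with $\phi(s)-s\phi'(s)$ bounded. Then $f\phi(\eta)\in H^1$ and $D\phi(\eta)=\phi'(\eta)D\eta$. In particular $\cB$ is an algebra, and $D$ satisfies the Leibniz rule on it.
  \item If $\rho[\Psi]=f^2$ and $\chi\in\cB$, then $\chi(x_1)\Psi$ is of class $H^1$, with
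  \begin{gather}
   \nabla_1(\chi(x_1)\Psi)=\chi(x_1)D_1\Psi+\frac{\nabla(\chi f)}{f}(x_1)\,\Psi, \label{product}\\
   N\int|\nabla_1(\chi(x_1)\Psi)|^2=\norm{\nabla(\chi f)}_2^2+N\int\chi(x_1)^2|D_1\Psi|^2 . \label{pythagoras}
  \end{gather}
  In particular $\chi(x_1)\dotsm\chi(x_N)\Psi\in\cW$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) Let $\eta_\delta=h/(f+\delta)$. The function $(f+\delta)\phi(\eta_\delta)-\delta\phi(0)$ is bounded by $C(f+|h|)$, and its gradient is
 \[
  \phi'(\eta_\delta)\nabla h+\big(\phi(\eta_\delta)-\eta_\delta\phi'(\eta_\delta)\big)\nabla f .
 \]
 We let $\delta\to0$ by dominated convergence. A corner $c$ of $\phi$ causes no trouble, because $\nabla h=c\nabla f$ a.e.\ on $\{\eta=c\}$. Products are obtained from squares by polarization.

 (ii) The functions $\chi_\delta=\chi f/(f+\delta)$ are uniformly bounded, and $f\nabla\chi_\delta\to fD\chi$ in $L^2$. Since $|\Psi|^2$ has marginal $f^2/N$, we can pass to the limit in $L^2$ in the identity $\nabla_1(\chi_\delta\Psi)=\chi_\delta\nabla_1\Psi+\nabla\chi_\delta\,\Psi$. This gives \eqref{product}, and \eqref{pythagoras} follows from $\int J_1\,dY=0$.
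\end{proof}

A linear isometry acting on the factor $\ell^2$ changes neither the density nor the energy of $\Psi$. Up to this freedom we have the following compactness property, which is essentially contained in \cite{Lieb}.

\begin{lemma}\label{compactness}
 Let $(\Psi_n)$ be bounded in $\cW$, with $\sqrt{\rho[\Psi_n]}\to f$ in $L^2$. After applying such isometries, a subsequence converges in $L^2$ and weakly in $\cW$ to some $\Psi$ with $\rho[\Psi]=f^2$.
\end{lemma}

\begin{proof}
 Take an orthonormal basis $(u_j)$ of $L^2(\rnd;(\C^q)^{\otimes N})$, let $P_k$ be the projection on the span of $u_1,\dotsc,u_k$, and write $\Psi_n=\sum_j a_{n,j}\otimes u_j$ with $a_{n,j}\in\ell^2$. By the Gram--Schmidt procedure we may assume that $a_{n,j}$ is supported in the first $j$ coordinates. Then, for fixed $k$, the $P_k\Psi_n$ form a bounded subset of a finite-dimensional space. The operator $K_R=\one_{B_R^N}(1-\Delta)^{-1/2}$ is compact, and
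 \[
  \norm{(1-P_k)\Psi_n}_2\leq\norm{(1-P_k)K_R}\,\norm{\Psi_n}_{H^1}+\Big(\int_{|x|>R}\rho[\Psi_n]\Big)^{1/2}.
 \]
 This is small uniformly in $n$ if first $R$ and then $k$ are large. Hence $(\Psi_n)$ is precompact in $L^2$.
\end{proof}

By \eqref{hyp-w}, $\cE(\Psi)+\norm{\Psi}_2^2$ is the square of an equivalent Hilbert norm on $\cW$. So the infimum defining $\cF(f)$ is attained. We call \emph{minimizer for $f$} any $\Psi$ attaining it; for such a state $\cG(f)=\int e$.

\section{Construction of trial states}\label{sec-trial}

In this section we compare the energies of two nearby densities. We begin with a variant of the construction of Harriman \cite{Har} and Lieb \cite{Lieb}. One particle receives an arbitrary density $s^2$, while the other particles and the antisymmetric factor are built from a fixed density $r^2$.

Let $r\in H^1$ with $r\geq0$ and $\norm{r}_2=1$, and let $\tau(x)$ be the integral of $r^2$ over the half-space $\{y:y^{(1)}<x^{(1)}\}$. The map $\tau$ sends $r^2dx$ to the Lebesgue measure on $[0,1]$. It is Lipschitz, with $|\nabla\tau|\leq\frac12\norm{\nabla(r^2)}_1\leq\norm{\nabla r}_2$.

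\begin{lemma}\label{reference}
 For every $s\in H^1$, $s\geq0$, there is a real wave-function $\Xi$ such that
 \[
  \rho[\Xi]=s^2+r^2\,k\circ\tau, \qquad
  \cE(\Xi)\leq\norm{\nabla s}_2^2+C\norm{r}_{H^1}^2\norm{s}_2^2,
 \]
 where $k$ is smooth, $k\geq0$ and $k,|k'|\leq c_N\norm{s}_2^2$. If $s$ is a multiple of $r$, then $\rho[\Xi]=Ns^2$.
\end{lemma}

\begin{proof}
 Let $\Theta(t_1,\dotsc,t_N)$ be the multiple of $\prod_{i<j}\sin\pi(t_j-t_i)$ with norm one in $L^2([0,1]^N)$. It is antisymmetric. Its square is $1$-periodic in each variable and invariant under common translations, so that
 \begin{equation}\label{marginal-theta}
  \int_{[0,1]^{N-1}}\Theta^2\,dt_2\dotsm dt_N=1\quad\text{for every }t_1 .
 \end{equation}
 Define
 \[
  \theta(X)=\Theta(\tau(x_1),\dotsc,\tau(x_N)),\qquad
  S_i(X)=s(x_i)\prod_{j\neq i}r(x_j),\qquad
  S=\Big(\sum_{i=1}^NS_i^2\Big)^{1/2},
 \]
 and let $\Xi$ be $N^{-1/2}S\theta$ times a real symmetric unit spin vector. By \eqref{marginal-theta} the density has the stated form, with
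 \[
  k(t)=(N-1)\int s(y)^2\,\Theta_2(t,\tau(y))\,dy,
 \]
 where $\Theta_2$ is the two-point marginal of $\Theta^2$ (and $k=0$ if $N=1$). This gives the assertions on $k$, and also the last one.

 Since $S\nabla S=\sum_iS_i\nabla S_i$ and $|\nabla S|^2\leq\sum_i|\nabla S_i|^2$, we have $|\nabla(S\theta)|^2\leq\sum_i|\nabla(S_i\theta)|^2$. By symmetry,
 \[
  \cE(\Xi)\leq\int\big(|\nabla(S_1\theta)|^2+WS_1^2\theta^2\big).
 \]
 When we expand $|\nabla_1(S_1\theta)|^2$ and integrate in $Y$, the mixed term is proportional to the derivative of \eqref{marginal-theta}, hence it vanishes. Thus
 \[
  \int|\nabla_1(S_1\theta)|^2=\norm{\nabla s}_2^2+\int S_1^2|\nabla_1\theta|^2\leq\norm{\nabla s}_2^2+C\norm{\nabla r}_2^2\norm{s}_2^2 .
 \]
 The derivatives in the other variables contribute at most $C\norm{\nabla r}_2^2\norm{s}_2^2$. In each term $w(x_i-x_j)S_1^2$, at least one of the two variables carries the factor $r^2$. Integrating in that variable first and using \eqref{hyp-w}, we bound the interaction by $C\norm{r}_{H^1}^2\norm{s}_2^2$.
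\end{proof}

Taking $r=|g|/\norm{g}_2$ and $s=|g|/\sqrt N$ we recover Lieb's bound: for every $g\in H^1$ there is a real wave-function $\Xi$ with
\begin{equation}\label{lieb-bound}
 \rho[\Xi]=g^2,\qquad 0\leq\cG(g)\leq\cF(g)\leq\cE(\Xi)\leq C\norm{g}_{H^1}^2 .
\end{equation}

\begin{prop}[Adding density]\label{adding}
 Let $a,s\in H^1$ be non-negative, with $a\neq0$ and $(c_N+1)\norm{s}_2^2\leq\norm{a}_2^2$. Then
 \[
  F[a^2+s^2]\leq F[a^2]+\norm{\nabla s}_2^2+C\,\frac{\norm{a}_{H^1}^2}{\norm{a}_2^2}\,\norm{s}_2^2 .
 \]
\end{prop}

\begin{proof}
 Apply Lemma \ref{reference} with $r=a/\norm{a}_2$, and let $t=(c_N+1)\norm{s}_2^2/\norm{a}_2^2\leq1$. Then
 \[
  a^2+s^2=(1-t)a^2+\rho[\Xi]+g^2,\qquad g=r\big((c_N+1)\norm{s}_2^2-k\circ\tau\big)^{1/2}.
 \]
 The bounds on $k$, $k'$ and $\nabla\tau$ give $\norm{g}_{H^1}\leq C\norm{r}_{H^1}\norm{s}_2$. We conclude by subadditivity, \eqref{lieb-bound} and $F[(1-t)a^2]\leq F[a^2]$.
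\end{proof}

The coefficient one in front of $\norm{\nabla s}_2^2$ is what makes the next proof work.

\begin{prop}[Removing density]\label{removing}
 Let $0\leq g\leq f$, with $\norm{f}_{H^1},\norm{g}_{H^1}\leq M$ and $\norm{g}_2\geq1/M$. Then
 \[
  \cG(g)\leq\cG(f)+C_M\int(f^2-g^2).
 \]
\end{prop}

\begin{proof}
 By \eqref{lieb-bound} we may assume that $\int(f^2-g^2)$ is smaller than a threshold depending on $M$. Let $\Psi$ be a minimizer for $f$, and let
 \[
  \chi=g/f\in\cB,\qquad P(Y)=\prod_{j\geq2}\chi(x_j)^2\leq1,\qquad \Psi'=\chi(x_1)\dotsm\chi(x_N)\Psi .
 \]
 Then $g^2=a^2+s^2$, where
 \[
  a^2=\rho[\Psi'],\qquad s(x)^2=N\int(1-P(Y))\,|\chi(x)\Psi(x,Y)|^2\,dY .
 \]
 By \eqref{HO}, $\norm{\nabla s}_2^2\leq N\int(1-P)|\nabla_1(\chi(x_1)\Psi)|^2$. On the other hand, the kinetic energy of $\Psi'$ is $N\int P|\nabla_1(\chi(x_1)\Psi)|^2$. Using $W\geq0$ and \eqref{pythagoras} we obtain
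 \begin{equation}\label{balance}
  \cF(a)+\norm{\nabla s}_2^2\leq N\int|\nabla_1(\chi(x_1)\Psi)|^2+\int W|\Psi|^2\leq\norm{\nabla g}_2^2+\cG(f).
 \end{equation}
 Moreover $1-P\leq\sum_{j\geq2}(1-\chi(x_j)^2)$, whence $\norm{s}_2^2\leq(N-1)\int(f^2-g^2)$. In particular $\norm{s}_2$ is small and $\norm{a}_2\geq1/(2M)$, while $\norm{a}_{H^1}\leq CM$ by \eqref{balance}. Proposition \ref{adding} and \eqref{balance} now give the claim.
\end{proof}

Passing from $f$ to $a$, and then from $a$ to $g$, we get the form in which these estimates will be used.

\begin{coro}\label{comparison}
 Let $f,a,s\in H^1$ be non-negative, with $a\leq f$, and let $g=\sqrt{a^2+s^2}$. Assume that $\norm{f}_{H^1},\norm{a}_{H^1}\leq M$, that $\norm{a}_2\geq1/M$, and that $\norm{s}_2$ is small enough, depending on $M$. Then
 \[
  \cG(g)\leq\cG(f)+\big(\norm{\nabla a}_2^2+\norm{\nabla s}_2^2-\norm{\nabla g}_2^2\big)+C_M\int(f^2-a^2+s^2).
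 \]
\end{coro}

\section{Bounded perturbations and the potential}\label{sec-bounded}

In this section and in the next one, $f$ need not be connected and the constants may depend on $f$. We fix a minimizer $\Psi$ for $f$, with the associated functions $e$, $J_i$ and $\mu$.

For $\eta\in\cB$ with $\eta\geq-1/2$ let
\[
 Q(\eta)=F[\rho(1+\eta)]-F[\rho]-\int\nabla f\cdot\nabla(f\eta).
\]
The function $Q$ is convex and $Q(0)=0$. Expanding $|\nabla(f\sqrt{1+\eta})|^2$ we find
\begin{equation}\label{QG}
 Q(\eta)=\cG\big(f\sqrt{1+\eta}\big)-\cG(f)+\int\rho\,\frac{|D\eta|^2}{4(1+\eta)} .
\end{equation}

\begin{lemma}\label{Q-bound}
 If $|\eta|\leq1/2$ and $\int\rho|D\eta|^2\leq1$, then
 \[
  Q(\eta)\leq C\int|\eta|(\rho+\mu)+\int\rho|D\eta|^2 .
 \]
\end{lemma}

\begin{proof}
 Let $\chi=\sqrt{1+\eta_+}$ and $\Psi'=\chi(x_1)\dotsm\chi(x_N)\Psi$, and call $g^2$ the density of $\Psi'$. Then
 \[
  g^2\geq\rho(1+\eta),\qquad \int\big(g^2-\rho(1+\eta)\big)\leq C\int|\eta|\rho,
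 \]
 and $\norm{g}_{H^1}\leq C$ by \eqref{HO} and \eqref{pythagoras}. With $\mathbf c=\nabla(\chi f)/(\chi f)$, formula \eqref{product} gives $\nabla_1\Psi'-\mathbf c(x_1)\Psi'=\prod_j\chi(x_j)\,D_1\Psi$. By \eqref{HO},
 \[
  N\int|\nabla_1\Psi'-\mathbf c(x_1)\Psi'|^2=\norm{\nabla\Psi'}_2^2-\norm{\nabla g}_2^2+\norm{\nabla g-\mathbf cg}_2^2 .
 \]
 Dropping the last term we obtain
 \[
  \cG(g)\leq\cE(\Psi')-\norm{\nabla g}_2^2\leq\int e\prod_{j=1}^N(1+\eta_+(x_j))\leq\cG(f)+C\int|\eta|\mu .
 \]
 It remains to apply Proposition \ref{removing} to $f\sqrt{1+\eta}\leq g$, and then \eqref{QG}.
\end{proof}

By convexity, the directional derivative $p(\eta)=\lim_{t\downarrow0}Q(t\eta)/t$ exists for every $\eta\in\cB$. It is sublinear, and $p\leq Q$ wherever $Q$ is defined. By Lemma \ref{Q-bound} and sublinearity,
\begin{equation}\label{p-lip}
 |p(\eta)-p(\eta')|\leq C\int|\eta-\eta'|(\rho+\mu).
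\end{equation}

\begin{defi}
 $\cV(f)$ is the set of all $V\in L^1(\rho\,dx)$ such that $\int V\rho\,\eta\leq p(\eta)$ for every $\eta\in\cB$.
\end{defi}

\begin{prop}\label{potentials}
 The set $\cV(f)$ is not empty, and $p(\eta)=\max_{V\in\cV(f)}\int V\rho\,\eta$. If $\norm{f}_{H^1}<M$ and $\norm{f}_2>1/M$, then every $V\in\cV(f)$ satisfies $V\geq-C_M$ and
 \begin{equation}\label{caccioppoli}
  \int|V|\rho\,\beta^2\leq\int\rho|D\beta|^2+C_M\int\rho\,\beta^2\qquad\text{for all }\beta\in\cB,\ \beta\geq0 .
 \end{equation}
\end{prop}

\begin{proof}
 Given $\eta_0\in\cB$, the Hahn--Banach theorem provides a linear functional $\ell\leq p$ on $\cB$ with $\ell(\eta_0)=p(\eta_0)$. By \eqref{p-lip} it is bounded in the norm of $L^1((\rho+\mu)dx)$, so it is represented by a function. Since $\mu=0$ where $\rho=0$, we can write $\ell(\eta)=\int V\rho\,\eta$ with $|V|\rho\leq C(\rho+\mu)$. This proves the first two assertions.

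 Now let $V\in\cV(f)$. For $\eta\geq0$, \eqref{QG} and Proposition \ref{removing} give $p(-\eta)\leq C_M\int\rho\eta$, whence $V\geq-C_M$. Proposition \ref{adding}, with $a=f$ and $s=\sqrt t\,f\beta$, gives
 \[
  p(\beta^2)\leq\norm{\nabla(f\beta)}_2^2-\int\nabla f\cdot\nabla(f\beta^2)+C_M\int\rho\beta^2=\int\rho|D\beta|^2+C_M\int\rho\beta^2 .
 \]
 Since $|V|\leq V+2C_M$, we get \eqref{caccioppoli} with a larger constant.
\end{proof}

The next lemma is a weak form of the Schr\"odinger equation.

\begin{lemma}\label{EL-lemma}
 Let $V\in\cV(f)$. For every symmetric, bounded and Lipschitz $m\colon\rnd\to\R$,
 \begin{equation}\label{EL}
  \int m\sum_{i=1}^NV(x_i)|\Psi|^2=\int me+\sum_{i=1}^N\int\nabla_im\cdot J_i .
 \end{equation}
 In particular
 \begin{equation}\label{EL1}
  \rho V+R=\mu,\qquad R(x):=N(N-1)\int V(x_2)|\Psi(x,Y)|^2\,dY .
 \end{equation}
\end{lemma}

\begin{proof}
 Define $\eta_m$ by $\rho\,\eta_m=N\int m|\Psi|^2dY$. If $m\geq1$, then $\rho\,\eta_m=\rho[\sqrt m\,\Psi]$, so $\sqrt{\eta_m}\in\cB$ and $\eta_m\in\cB$. Adding a constant, we see that $\eta_m\in\cB$ for every $m$. The state $(1+tm)\Psi$ has density $\rho(1+\xi_t)$, with $\xi_t=2t\eta_m+t^2\eta_{m^2}$. For small $|t|$ we have $\int V\rho\,\xi_t\leq Q(\xi_t)$, hence
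 \[
  \cE((1+tm)\Psi)\geq\cE(\Psi)+\int\nabla f\cdot\nabla(f\xi_t)+\int V\rho\,\xi_t .
 \]
 Equality holds at $t=0$, so the derivatives of the two sides coincide there. Writing $\nabla_i\Psi=D_i\Psi+\bb(x_i)\Psi$, half the derivative of the left-hand side is
 \[
  \int me+\sum_i\int\nabla_im\cdot J_i+N\int\Big(\bb(x_1)\cdot\big(\nabla_1m\,|\Psi|^2+2mJ_1\big)+m|\bb(x_1)|^2|\Psi|^2\Big).
 \]
 The last integral, with its factor $N$, equals $\int(\bb\cdot\nabla(\rho\eta_m)-|\bb|^2\rho\eta_m)=\int\nabla f\cdot\nabla(f\eta_m)$. This proves \eqref{EL}. To get \eqref{EL1}, take $m=\sum_j\zeta(x_j)$ and recall that $\int J_1\,dY=0$.
\end{proof}

\begin{lemma}[Uniqueness]\label{uniqueness}
 Let $V,V'\in L^1(\rho\,dx)$ both satisfy \eqref{EL} for all $m$. Then each set $\{V-V'>c\}$ splits $f$. If $f$ is connected, then $V=V'$; in particular $\cV(f)$ has exactly one element.
\end{lemma}

\begin{proof}
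 Let $\phi=V-V'$. The function $\sum_i\phi(x_i)|\Psi|^2$ is symmetric and integrable, so it vanishes a.e.\ by \eqref{EL}. Hence, with $A=\{\phi>c\}$ and $B=\{Y:\sum_{j\geq2}\phi(x_j)<-c\}$,
 \[
  \one_A(x_1)\Psi=\one_B(Y)\Psi\quad\text{a.e.}
 \]
 The right-hand side has a square integrable gradient in $x_1$, because $\one_B$ does not depend on $x_1$. By \eqref{HO}, $f\one_A\in H^1$. If $f$ is connected, it follows that $\phi$ is a.e.\ constant on $\{f>0\}$. The constant is zero, since $\sum_i\phi(x_i)|\Psi|^2=0$.
\end{proof}

The convergence of the difference quotients to $p$ is uniform on bounded subsets of $\cB$, in the following sense.

\begin{lemma}\label{uniform}
 Let $\eps_n\to0^+$, and let $\zeta_n\in\cB$ be such that $\norm{\zeta_n}_\infty$ and $\int\rho|D\zeta_n|^2$ are bounded. Then
 \[
  \cG\big(f\sqrt{1+\eps_n\zeta_n}\big)=\cG(f)+\eps_np(\zeta_n)+o(\eps_n).
 \]
\end{lemma}

\begin{proof}
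 By \eqref{QG} and $p\leq Q$, it is enough to prove that $Q(\eps_n\zeta_n)\leq\eps_np(\zeta_n)+o(\eps_n)$. The sequence $f\zeta_n$ is bounded in $H^1$. So every subsequence has a further subsequence along which $\zeta_n\to\zeta$ a.e.\ on $\{f>0\}$, for some $\zeta\in\cB$. By dominated convergence $\int|\zeta_n-\zeta|(\rho+\mu)\to0$. Convexity and Lemma \ref{Q-bound} give
 \[
  Q(\eps_n\zeta_n)\leq\tfrac12Q(2\eps_n\zeta)+\tfrac12Q\big(2\eps_n(\zeta_n-\zeta)\big)\leq\eps_np(\zeta)+o(\eps_n),
 \]
 and $p(\zeta_n)\to p(\zeta)$ by \eqref{p-lip}.
\end{proof}

\begin{rema}\label{example}
 At a disconnected density differentiability may fail. Let $N=2$, $q=1$ and $w=0$. Take two congruent cubes at positive distance, with Dirichlet eigenvalues $\lambda_1<\lambda_2\leq\dotsb$ and normalized positive ground states $f_1,f_2$. Let $\rho_t=(1+t)f_1^2+(1-t)f_2^2$ for $|t|<1$. Then $F[\rho_0]=2\lambda_1$. By the Pauli principle, a cube containing mass $1+|t|$ has kinetic energy at least $\lambda_1+|t|\lambda_2$, so $F[\rho_t]\geq2\lambda_1+|t|(\lambda_2-\lambda_1)$.
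\end{rema}

\section{Perturbations in Sobolev norms}\label{sec-sobolev}

We now consider perturbations $h$ for which $h/f$ is unbounded. The idea is to truncate $h/f$ at a large multiple of the norm of $h$, and to show that the part which is cut off is negligible.

Let $h\in H^1$ vanish a.e.\ on $\{f=0\}$, and let $\eta=h/f$. For $0<\lambda\leq1/4$ we put
\[
 \bar\eta=\max\{-\lambda,\min\{\eta,\lambda\}\}\in\cB,\qquad
 \cT_\lambda(h)=\frac{\norm{h}_{H^1}^2}{\lambda}+\int_{\{|\eta|>\lambda/4\}}|\eta||\nabla f|^2 .
\]
Since $fD\eta=\nabla h-\eta\nabla f$ and $f\eta=h$, we have
\begin{equation}\label{tail}
 \int_{\{|\eta|>\lambda/4\}}\rho\,\Big(\frac{|D\eta|^2}{|\eta|}+|\eta|+\eta^2\Big)\leq C\,\cT_\lambda(h).
\end{equation}

\begin{lemma}[Truncation]\label{truncation}
 With constants independent of $h$ and $\lambda$:
 \begin{enumerate}[(i)]
  \item $\int|V|\rho\,|\eta-\bar\eta|\leq C\,\cT_\lambda(h)$ for every $V\in\cV(f)$;
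  \item $|\cG(f+h)-\cG(f(1+\bar\eta))|\leq C\,\cT_\lambda(h)$, provided that $\cT_\lambda(h)\leq1/C$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) For $L>\lambda$ let $\beta=2\big(\sqrt{\min\{|\eta|,L\}}-\sqrt\lambda/2\big)_+\in\cB$. This function vanishes where $|\eta|\leq\lambda/4$, and it satisfies $\beta^2\leq4|\eta|$ and $|D\beta|^2\leq|D\eta|^2/|\eta|$. Where $|\eta|\geq\lambda$ we have $\beta^2\geq\min\{|\eta|,L\}$. We apply \eqref{caccioppoli} and \eqref{tail}, and let $L\to\infty$.

 (ii) Let $g_1,g_2$ be the functions $|f+h|$ and $f(1+\bar\eta)$, in either order. Define
 \[
  \alpha=\min\Big\{\frac\pi2,\ 2\pi\Big(\sqrt{|\eta|}-\frac{\sqrt\lambda}{2}\Big)_+\Big\},\qquad
  a=g_1\cos\alpha,\qquad s=g_1\sin\alpha .
 \]
 We have $\alpha=0$ where $|\eta|\leq\lambda/4$, and $\alpha=\pi/2$ where $|\eta|\geq1/4$. By Lemma \ref{calculus}(i), $a,s\in H^1$.

 We claim that $a\leq g_2$. Where $|\eta|\leq\lambda$ this is clear, since $g_1=g_2$. Elsewhere $\alpha\geq\min\{\pi/2,\pi\sqrt{|\eta|}\}$, and the inequality $\cos\alpha\leq1-4\alpha^2/\pi^2$, valid on $[0,\pi/2]$, gives $\cos\alpha\leq(1-4|\eta|)_+$. Both $g_1$ and $g_2$ lie between $f(1-|\eta|)_+$ and $f(1+|\eta|)$. Therefore
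 \[
  a\leq f(1+|\eta|)(1-4|\eta|)_+\leq f(1-|\eta|)_+\leq g_2 .
 \]

 Next, the chain rule gives
 \[
  |\nabla a|^2+|\nabla s|^2-|\nabla g_1|^2=g_1^2|D\alpha|^2\leq C\rho\,\frac{|D\eta|^2}{|\eta|}\,\one_{\{\lambda/4<|\eta|<1/4\}} .
 \]
 The functions $s^2$ and $g_2^2-a^2=g_2^2-g_1^2+s^2$ vanish where $|\eta|\leq\lambda/4$. They are bounded by $C\rho(|\eta|+\eta^2)$, because $\sin^2\alpha\leq\min\{1,4\pi^2|\eta|\}$. By \eqref{tail}, these three quantities have integrals at most $C\cT_\lambda(h)$.

 If $\cT_\lambda(h)$ is small, then $g_1$, $g_2$ and $a$ are bounded in $H^1$ and bounded away from zero in $L^2$, by constants depending only on $f$, and $\norm{s}_2$ is small. Corollary \ref{comparison}, with $g_2$ in the role of $f$, yields $\cG(g_1)\leq\cG(g_2)+C\cT_\lambda(h)$.
\end{proof}

We can now prove the first order expansion at an arbitrary density.

\begin{thm}\label{general}
 Let $h_n\in H^1$ vanish a.e.\ on $\{f=0\}$, and let $\norm{h_n}_{H^1}\leq\eps_n\to0^+$. Assume that
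 \begin{equation}\label{UI}
  \omega(K):=\sup_n\frac1{\eps_n}\int_{\{|h_n|>K\eps_nf\}}|h_n|\frac{|\nabla f|^2}{f}\longrightarrow0\qquad\text{as }K\to\infty .
 \end{equation}
 Then
 \[
  \cF(f+h_n)=\cF(f)+2\int\nabla f\cdot\nabla h_n+2\sup_{V\in\cV(f)}\int Vfh_n+o(\eps_n).
 \]
\end{thm}

\begin{proof}
 Fix a large $K$ and truncate $\eta_n=h_n/f$ at the level $\lambda_n=K\eps_n$, which is at most $1/4$ for large $n$. Then
 \[
  \cT_{\lambda_n}(h_n)\leq\eps_n\big(K^{-1}+\omega(K/4)\big),\qquad
  \int\rho|D\bar\eta_n|^2\leq2\eps_n^2+2\lambda_n^2\norm{\nabla f}_2^2 .
 \]
 So $\zeta_n=(2\bar\eta_n+\bar\eta_n^2)/\eps_n$ satisfies the assumptions of Lemma \ref{uniform}. Together with \eqref{p-lip}, that lemma gives
 \[
  \cG(f(1+\bar\eta_n))=\cG(f)+2p(\bar\eta_n)+o(\eps_n).
 \]
 By Proposition \ref{potentials}, $p(\bar\eta_n)=\max_V\int V\rho\,\bar\eta_n$. Using both parts of Lemma \ref{truncation} we obtain
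 \[
  \limsup_{n\to\infty}\frac1{\eps_n}\Big|\cG(f+h_n)-\cG(f)-2\sup_{V\in\cV(f)}\int Vfh_n\Big|\leq C\big(K^{-1}+\omega(K/4)\big),
 \]
 with $C$ independent of $K$. We let $K\to\infty$ and add the expansion of $\norm{\nabla(f+h_n)}_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
 By Lemma \ref{uniqueness}, $\cV(f)=\{V\}$, and $V$ is bounded below by Proposition \ref{potentials}. Lemma \ref{truncation}(i) with $\lambda=1/4$ gives
 \begin{equation}\label{bounded}
  \int|V|f|h|\leq C\Big(1+\norm{h}_{H^1}^2+\int|h|\frac{|\nabla f|^2}{f}\Big).
 \end{equation}
 By the Cauchy--Schwarz inequality, the right-hand side is bounded on the unit ball of $X_f$. If $\eps_n=\norm{h_n}_f\to0$, Chebyshev's inequality gives $\omega(K)\leq1/K$, and \eqref{expansion} follows from Theorem \ref{general}. Finally, \eqref{expansion} determines $V$, because $f\zeta\in X_f$ for every $\zeta\in C_c^\infty(\R^d)$.
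\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
 Let $\sigma=|\nabla f|^2/f\in H^{-1}$. The right-hand side of \eqref{bounded} is now bounded on the unit ball of $H^1$. To verify \eqref{UI} with $\eps_n=\norm{h_n}_{H^1}$, it suffices to show that
 \[
  \int_{S_n}\sigma|k_n|\to0,\qquad S_n=\{|k_n|>K_nf\},
 \]
 whenever $\norm{k_n}_{H^1}\leq1$ and $K_n\to\infty$. Since $\int_{S_n}f^2\leq K_n^{-2}$ and $f>0$ a.e., we may assume that $\one_{S_n}\to0$ a.e. Let $G\geq0$ be the kernel of $(1-\Delta)^{-1}$. Then
 \[
  \Big(\int_{S_n}\sigma|k_n|\Big)^2\leq\norm{\sigma\one_{S_n}}_{H^{-1}}^2=\iint_{S_n\times S_n}\sigma(x)G(x-y)\sigma(y)\,dx\,dy .
 \]
 This tends to zero by dominated convergence, as the integral over the whole space is $\norm{\sigma}_{H^{-1}}^2$.

 Now let $f\in H^2$ be locally bounded away from zero. If $f\one_A\in H^1$, then $\one_A\in W^{1,1}_{\mathrm{loc}}$ and its gradient is zero, so $f$ is connected. As in \cite{LV}, an integration by parts along lines gives, for $\delta>0$,
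 \[
  \int\frac{|\partial_jf|^4}{(f+\delta)^2}=3\int\frac{|\partial_jf|^2\,\partial_j^2f}{f+\delta},
  \qquad\text{hence}\qquad
  \int\frac{|\partial_jf|^4}{(f+\delta)^2}\leq9\int|\partial_j^2f|^2 .
 \]
 Letting $\delta\to0$ we find $\sigma\in L^2\subset H^{-1}$.
\end{proof}

\section{Continuity of the potential}\label{sec-continuity}

We prove a statement slightly stronger than Theorem \ref{main-3}, in which only the limit is assumed to be connected.

\begin{thm}\label{continuity}
 Let $0\leq f_n\to f$ in $H^1$, with $f$ connected, and let $V_n\in\cV(f_n)$. Then $V_nf_n^2\to V[\rho]\rho$ in $L^1(\R^d)$.
\end{thm}

\begin{proof}
 Write $\rho_n=f_n^2$. We may pass to subsequences freely. We shall use twice the following consequence of Fatou's lemma and the Riesz--Scheff\'e theorem, for $p=2$ and $p=1$: if $u_n\to u$ a.e.\ on a set outside which $u$ vanishes, and $\norm{u_n}_p\to\norm{u}_p$, then $u_n\to u$ in $L^p$.

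 \emph{Step 1: $\limsup\cF(f_n)\leq\cF(f)$.} Let $g_n=\min\{f,f_n\}$, so that $g_n\to f$ in $H^1$. For $c<1$ close to $1$, put $a_n=cg_n\leq f$ and $s_n=(f_n^2-a_n^2)^{1/2}$. By Lemma \ref{calculus}(i), $s_n\in H^1$ and
 \[
  \nabla s_n=\frac{f_n}{s_n}\nabla f_n-c^2\frac{g_n}{s_n}\nabla g_n .
 \]
 The two quotients are bounded by $(1-c^2)^{-1/2}$ and converge to this number a.e.\ on $\{f>0\}$. Hence $s_n\to\sqrt{1-c^2}\,f$ in $H^1$. Corollary \ref{comparison} gives $\limsup\cG(f_n)\leq\cG(f)+C(1-c^2)$, and we let $c\to1$.

 \emph{Step 2: convergence of the minimizers.} Let $\Psi_n$ be minimizers for $f_n$. By \eqref{lieb-bound} and Lemma \ref{compactness}, we may assume that $\Psi_n\to\Psi$ in $L^2$, a.e., and weakly in $\cW$. By Step 1,
 \[
  \cF(f)\leq\cE(\Psi)\leq\liminf\cE(\Psi_n)\leq\limsup\cE(\Psi_n)\leq\cF(f).
 \]
 So $\Psi$ is a minimizer for $f$, and the convergence is strong in $\cW$. With $\bb_n=\nabla f_n/f_n$, we have $\bb_n(x_1)\Psi_n\to\bb(x_1)\Psi$ a.e.\ on $\{f(x_1)>0\}$. The squared $L^2$ norms $\norm{\nabla f_n}_2^2/N$ converge too, so the convergence holds in $L^2$. Consequently $e_n\to e$, $J_{n,i}\to J_i$ and $\mu_n\to\mu$ in $L^1$.

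 \emph{Step 3: $V_n\rho_n$ converges in $L^1$.} By Proposition \ref{potentials}, $V_n\geq-C$ uniformly in $n$. Then \eqref{EL1} gives
 \begin{equation}\label{two-sided}
  -C\rho_n\leq V_n\rho_n\leq\mu_n+C\rho_n .
 \end{equation}
 It follows that $\int_{\{V_n>L\}}\rho_n\leq C/L$. Since $\rho_n\to\rho$ and $\mu_n\to\mu$ in $L^1$, and $\mu\,dx$ is absolutely continuous with respect to $\rho\,dx$, we deduce from \eqref{two-sided} that
 \begin{equation}\label{equi}
  \lim_{L\to\infty}\limsup_{n\to\infty}\int_{\{V_n>L\}}V_n\rho_n=0 .
 \end{equation}
 Let $R_n$ be as in \eqref{EL1}, and define $R_n^L$ in the same way with $\min\{V_n,L\}$ in place of $V_n$. We may assume that $\min\{V_n,L\}$ converges weakly-$*$ in $L^\infty$ for each integer $L$. As $|\Psi_n|^2\to|\Psi|^2$ in $L^1$, dominated convergence shows that $R_n^L$ converges in $L^1$. Moreover $\norm{R_n-R_n^L}_1\leq(N-1)\int_{\{V_n>L\}}V_n\rho_n$. By \eqref{equi}, $(R_n)$ is a Cauchy sequence in $L^1$, and so is $V_n\rho_n=\mu_n-R_n$. By \eqref{two-sided}, the limit has the form $V'\rho$.

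 \emph{Step 4: identification of the limit.} We may assume that $V_n\to V'$ a.e.\ on $\{f>0\}$. The non-negative functions $(V_n(x_1)+C)|\Psi_n|^2$ converge to $(V'(x_1)+C)|\Psi|^2$ a.e.\ on $\{f(x_1)>0\}$, and their integrals converge. Hence they converge in $L^1$. Passing to the limit in \eqref{EL}, we see that $V'$ satisfies \eqref{EL} for $\Psi$. By Lemma \ref{uniqueness}, $V'=V[\rho]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-xc}]
 By \eqref{hyp-w}, $\norm{w*(gh)}_\infty\leq C\norm{g}_{H^1}\norm{h}_{H^1}$. So the Hartree energy is a continuous quartic form in $\sqrt\rho$, and $w*\rho\in L^\infty$ depends continuously on $\sqrt\rho$. We subtract \eqref{expansion} for $w=0$ from \eqref{expansion} for $w$; the gradient terms cancel. To replace $2fh$ by $\rho'-\rho=2fh+h^2$, apply \eqref{caccioppoli} to $\beta=\min\{|h|/f,L\}$ and let $L\to\infty$. This gives $\int|V|h^2\leq C\norm{h}_f^2$, and likewise for $V_0$. The continuity follows from Theorem \ref{continuity}.
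\end{proof}

\section{Ground states of atoms and molecules}\label{sec-ground}

In this final section we prove Theorem \ref{main-4}. With $v$ and $E$ as in its statement, let
\[
 \cE_v(\Psi)=\cE(\Psi)+\int\Big(v-\frac EN\Big)\rho[\Psi],\qquad
 \cF_v(g)=\cF(g)+\int\Big(v-\frac EN\Big)g^2 .
\]
Both are non-negative, and $\cE_v(\Psi)=0$ exactly when every non-zero component of $\Psi$ is a ground state eigenfunction.

\begin{lemma}\label{connected}
 If $\Psi\neq0$ and $\cE_v(\Psi)=0$, then $f=\sqrt{\rho[\Psi]}$ is a.e.\ positive and connected.
\end{lemma}

\begin{proof}
 The set of configurations in which no electron sits on a nucleus or on another electron is open, connected and of full measure. The potential is real analytic there, and so are the eigenfunctions, by elliptic regularity. Hence a non-zero eigenfunction is non-zero a.e. In particular $f>0$ a.e.

 Suppose that $A$ splits $f$, and that both $A$ and its complement have positive measure. Then $\one_A\in\cB$ and $D\one_A=0$. Let $\Omega_k$ be the set of configurations with exactly $k$ particles in $A$. Its indicator is a polynomial in the functions $\one_A(x_i)$. By Lemma \ref{calculus}(ii), $\Psi_k=\one_{\Omega_k}\Psi$ belongs to $\cW$ and $\nabla\Psi_k=\one_{\Omega_k}\nabla\Psi$. Thus $\sum_{k=0}^N\cE_v(\Psi_k)=\cE_v(\Psi)=0$, so $\cE_v(\Psi_k)=0$ for every $k$. But $\Psi_k$ vanishes on the complement of $\Omega_k$, which has positive measure. Therefore $\Psi_k=0$ for all $k$, a contradiction.
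\end{proof}

To treat wave-functions instead of mixed states, we store the excited part of a mixed state in the imaginary part of a wave-function.

\begin{lemma}\label{purification}
 If $E$ is a simple isolated eigenvalue, then for all $g\in H^1$
 \[
  0\leq F_\LL[g^2]-F[g^2]\leq C\,\cF_v(g).
 \]
\end{lemma}

\begin{proof}
 The Hamiltonian is real, so its ground state $\psi_0$ can be taken real. Let $\Psi=(\psi_k)$ be a minimizer for $|g|$. Replacing each component by its real and imaginary parts, we may assume that all the $\psi_k$ are real. After an orthogonal transformation of $\ell^2$, we may also assume that $\psi_k$ is orthogonal to $\psi_0$ in $L^2$ for all $k\geq2$. Let $\Psi'=(\psi_k)_{k\geq2}$. The spectral gap and Hardy's inequality give
 \[
  \norm{\Psi'}_{H^1}^2\leq C\,\cE_v(\Psi')\leq C\,\cE_v(\Psi)=C\,\cF_v(g).
 \]
 By \eqref{lieb-bound} and \eqref{HO}, there is a real wave-function $\Xi$ with $\rho[\Xi]=\rho[\Psi']$ and $\cE(\Xi)\leq C\norm{\Psi'}_{H^1}^2$. Since $\psi_1$ and $\Xi$ are real, the wave-function $\psi=\psi_1+i\,\Xi$ satisfies
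 \[
  \rho[\psi]=\rho[\psi_1]+\rho[\Xi]=g^2,\qquad
  \cE(\psi)=\cE(\psi_1)+\cE(\Xi)\leq F[g^2]+C\,\cF_v(g). \qedhere
 \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-4}]
 By Lemma \ref{connected} and Theorem \ref{main-1}, $\cF$ is differentiable at $f$ in $X_f$. So is $\cF_v$, because $g\mapsto\int vg^2$ is a bounded quadratic form on $H^1$. Since $\cF_v\geq0=\cF_v(f)$, the derivative of $\cF_v$ at $f$ is zero, that is,
 \[
  \int\nabla f\cdot\nabla h+\int\Big(V[\rho]+v-\frac EN\Big)fh=0\qquad\text{for all }h\in X_f .
 \]
 Inserting this in \eqref{expansion} gives \eqref{euler}. Inserting it in \eqref{expansion} for $w=0$, and recalling that $V_0[\rho]=V[\rho]-w*\rho-v_\xc[\rho]$, gives \eqref{euler-KS}. Finally $\cF_v(f+h)=o(\norm{h}_f)$, so the assertion on $F_\LL$ follows from Lemma \ref{purification}.
\end{proof}

\begin{rema}
 If in addition $|\nabla f|^2/f\in H^{-1}$, the same argument with Theorem \ref{main-2} in place of Theorem \ref{main-1} gives all the conclusions of Theorem \ref{main-4} for every $h\in H^1$, with remainder $o(\norm{h}_{H^1})$.
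\end{rema}

\end{document}
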